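\documentclass[a4paper,reqno]{amsart}
\usepackage{mathtools,amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Sn}{\mathbb{S}^{d-1}}
\newcommand{\hn}{\mathcal{H}^{d-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Rig}{\mathcal{R}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sm}{\setminus}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\hmu}{\widehat{\mu}}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
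\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{A sharp decomposition and compactness theorem in $G(S)BD$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, a $GBD$ function is the sum of a bounded $BD$ function and of a piecewise infinitesimal rigid motion whose interfaces lie in the set of large jumps, up to an arbitrarily small fraction of the energy. This strengthens the compactness theorem of Chambolle and Crismale: a bounded sequence can be made convergent while adding a vanishing amount of new crack. It also follows that $GBD$ functions are approximately differentiable a.e., and that $\hn(S_u\sm J_u)=0$ for every $u\in BD$.
\end{abstract}

\maketitle

\section{Introduction}

The spaces $G(S)BD$ of \emph{generalized (special) functions of bounded deformation}, due to Dal Maso~\cite{DM13}, are the energy spaces of fracture in linearized elasticity. The model case is the Griffith energy~\cite{FM}
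\begin{equation}\label{eq:Griffith}
\int_\Omega \mathbb{C}e(u):e(u)\dd x+\hn(J_u),
\end{equation}
where $\Omega\subset\R^d$, $d\ge2$, $e(u)$ is the symmetrized gradient of the displacement $u$, and $J_u$ is its jump set. A bound on \eqref{eq:Griffith} gives a bound on the measure $\hmu_u$ which defines $GBD$ (see Section~\ref{sec:notation}). It gives no bound on $u$, because the pieces cut out by the crack can move freely.

After the results of \cite{CC21,CCSNS} in $GSBD^p$, $p>1$, and of \cite{AT} in $GBD$, Chambolle and Crismale proved the following general statement \cite[Theorem~1.1]{CC}. If $\Omega$ is a bounded domain and $\sup_k\hmu_{u_k}(\Omega)<+\infty$, then along a subsequence there are a Caccioppoli partition $\Pa=(P_n)_n$ of $\Omega$, infinitesimal rigid motions $a^n_k$, and $u\in GBD(\Omega)$ such that
\begin{subequations}\label{eq:CC}
\begin{gather}
|a_k^n-a_k^{n'}|\to+\infty\quad\text{a.e.\ in }\Omega,\text{ for }n\ne n',\label{eq:CCa}\\
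u_k-\textstyle\sum_n a_k^n\chi_{P_n}\to u\quad\text{a.e.\ in }\Omega,\label{eq:CCb}\\
\hn(\Omega\cap\partial^*\Pa)\le\lim_{\sigma\to\infty}\liminf_{k\to\infty}\hn(J^\sigma_{u_k}),\label{eq:CCc}
\end{gather}
\end{subequations}
where $J^\sigma_u:=\{x\in J_u:|[u](x)|\ge\sigma\}$. The same authors later showed that it is enough to control finitely many slicing directions~\cite{CC25}.

This statement bounds no norm of the corrected sequence. Moreover, the correction creates new cracks, since $\partial^*\Pa$ need not meet $J_{u_k}$: for $u_k=ke_1\chi_{\{x_1>1/k\}}$ it doubles the crack. When the full gradient is controlled, both defects can be removed with the coarea formula~\cite{Fri19}. No such formula is available for $e(u)$. For $d=2$ and $u\in GSBD^2$ a substitute is the piecewise Korn inequality of Friedrich~\cite{Fri18}, with its sharp form by Friedrich and Solombrino~\cite{FS}, on which the existence of quasistatic crack growth in the plane rests. In higher dimension the known inequalities~\cite{CCF,CCS} are effective only when the jump set is small.

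In this paper we prove a sharp piecewise Korn--Poincar\'e inequality in every dimension and in the whole of $GBD$.

\begin{theorem}\label{thm:dec}
There is $C=C(d)$ such that the following holds for every $\theta\in(0,1)$, with $C_\theta:=\exp(C\theta^{-d-1})$. Let $\Omega\subset\R^d$ be a bounded open set with $\hn(\partial\Omega)<+\infty$, let $u\in GBD(\Omega)$, and set $\Lambda:=\hmu_u(\Omega)+\hn(\partial\Omega)$. Then there are a Caccioppoli partition $\Pa=(P_n)_n$ of $\Omega$ and a piecewise rigid motion $a=\sum_na^n\chi_{P_n}$ such that $u-a\in BD(\Omega)\cap L^\infty(\Omega;\R^d)$ and
\begin{subequations}
\begin{gather}
\|u-a\|_{L^\infty(\Omega)}\le C_\theta,\qquad |\mathrm{E}(u-a)|(\Omega)\le C_\theta\Lambda,\label{eq:deca}\\
\hn(\Omega\cap\partial^*\Pa)\le C\Lambda,\qquad \hn\big((\Omega\cap\partial^*\Pa)\sm J^1_u\big)\le\theta\Lambda.\label{eq:decb}
\end{gather}
\end{subequations}
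\end{theorem}

The sum of a $BD$ function and of a piecewise rigid motion is in $GBD$, by slicing, so the theorem characterizes this space. It gives the following stronger form of \eqref{eq:CC}.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^d$ be a bounded domain, let $\sup_k\hmu_{u_k}(\Omega)<+\infty$, and let $\Pa$, $a_k^n$, $u$ be as in \eqref{eq:CC}. Along a further subsequence there are Caccioppoli partitions $\Pa_k=(P^n_k)_n$ of $\Omega$ and $\sigma_k\to+\infty$ such that $\sum_n|P^n_k\triangle P_n|\to0$ and
\begin{subequations}
\begin{gather}
y_k:=u_k-\textstyle\sum_na^n_k\chi_{P^n_k}\to u\quad\text{a.e.\ in }\Omega,\label{eq:maina}\\
\hn\big((\Omega\cap\partial^*\Pa_k)\sm J^{\sigma_k}_{u_k}\big)\to0.\label{eq:mainb}
\end{gather}
\end{subequations}
In particular $e(y_k)=e(u_k)$ and $\hn(J_{y_k}\sm J_{u_k})\to0$.

If moreover $\hn(\partial\Omega)<+\infty$, then for every $\theta>0$ there are piecewise rigid motions $b_k$ with $\hn(J_{b_k}\sm J^1_{u_k})\le\theta$ such that $u_k-b_k$ is bounded in $BD(\Omega)\cap L^\infty(\Omega;\R^d)$. A subsequence of $u_k-b_k$ converges weakly$^*$ in $BD(\Omega)$, and strongly in $L^q(\Omega;\R^d)$ for all $q<\infty$.
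\end{theorem}

We state two more consequences. The first is the form taken by Theorem~\ref{thm:dec} for brittle energies.

\begin{corollary}\label{cor:KP}
Let $\Omega$, $\theta$ be as in Theorem~\ref{thm:dec}, let $u\in GSBD(\Omega)$ with $e(u)\not\equiv0$, and assume that $S:=\hn(J_u)+\hn(\partial\Omega)$ is finite. Then there is a piecewise rigid motion $a$ such that
\[
\hn(J_a\sm J_u)\le2\theta S,\qquad S\|u-a\|_{L^\infty(\Omega)}+|\mathrm{E}(u-a)|(\Omega)\le3C_\theta\|e(u)\|_{L^1(\Omega)}.
\]
\end{corollary}

\begin{corollary}\label{cor:fine}
Every $u\in GBD(\Omega)$ is approximately differentiable a.e., and has an approximate limit at $\hn$-a.e.\ point of $\Omega\sm J_u$. If $u\in BD(\Omega)$ and $S_u$ is the complement of the set of its Lebesgue points, then $\hn(S_u\sm J_u)=0$.
\end{corollary}

Approximate differentiability was known in $GSBD^p$, $p>1$~\cite{CCS}, and is listed as open for $GBD$ in~\cite{DMD}. The last assertion answers a question which goes back to Ambrosio, Coscia and Dal Maso~\cite{ACD} (see also~\cite{DPR}). It was known in $SBD^p$, $p>1$~\cite[Theorem~4.1]{CFI}. We do not prove an $L^q$ bound for the full gradient of $u-a$, which \cite{Fri18} provides in $GSBD^2$ when $d=2$. Nor do we claim that our $C_\theta$ is optimal, although it must blow up as $\theta\to0$ (Remark~\ref{rem:theta}).

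As in~\cite{CC}, we follow rigid approximations of $u$ along dyadic cubes. We first show that, outside a family of cubes of controlled total perimeter, $u$ is close to one rigid motion, or to two rigid motions separated by a hyperplane. Here we adapt the quantitative differentiation along lines of Cheeger, Kleiner and Naor~\cite{CKN}. The main difficulty is that small errors may add up over many scales. We show that they do not as long as the strain keeps its direction, because suitable averages of $u$ on cones are then monotone, and we bound the total cost of the changes of direction. The idea of paying for such changes with the growth of the $L^1$ norm across scales comes from \cite{ASW,Sto}; we implement it with dual fields and a play operator. Finally, the interfaces which are not cracks are removed by a random rounding in the spirit of~\cite{CKR}.

The paper is organized as follows. Section~\ref{sec:prelim} fixes the notation and contains the rigidity results at one scale. Theorem~\ref{thm:dec} is proved in Section~\ref{sec:dec}. Theorem~\ref{thm:main} and the corollaries are deduced in Section~\ref{sec:comp}.

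\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}\label{sec:notation}
The letters $C,c$ denote positive constants which depend only on $d$, unless a subscript indicates otherwise. We write $|E|$ for the Lebesgue measure, $tB$ for the concentric dilation of a ball $B$, and $\|a\|_B:=\sup_B|a|$. The space $\M$ of symmetric $d\times d$ matrices carries the Frobenius product. We fix a set $V\subset\Sn$ such that the matrices $\xi\otimes\xi$, $\xi\in V$, form a basis of $\M$.

By $\Rig$ we denote the space of \emph{(infinitesimal) rigid motions} $x\mapsto Wx+p$, with $W$ skew-symmetric. By equivalence of norms and compactness, there is $C_1\ge1$ such that for $a\in\Rig$ and every ball $B$
\begin{equation}\label{eq:remez}
|\{|a|\le t\}\cap B|\ge4^{-d-1}|B|\quad\Longrightarrow\quad\|a\|_B\le C_1t.
\end{equation}

A \emph{Caccioppoli partition} is a countable partition $\Pa=(P_n)_n$ with finite sum of the perimeters, and $\partial^*\Pa:=\bigcup_n\partial^*P_n$. A \emph{piecewise rigid motion} is a function which is rigid on each set of such a partition. We recall that $\hn$-a.e.\ point is a density point of one $P_n$, or lies in the reduced boundary of exactly two of them. On a bounded Lipschitz open set, partitions ordered by decreasing volume and with bounded total perimeter are compact for the convergence in measure \cite[Theorems~4.17, 4.19, Remark~4.20]{AFP}.

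We use the following facts on $BD$, see \cite{Tem,ACD}. A function $v\in BD$ is approximately differentiable a.e., and has one-sided traces $\hn$-a.e.\ on every rectifiable set. On a ball $B$, the embedding of $BD$ in $L^1$ is compact, and $\inf_{a\in\Rig}\|v-a\|_{L^{d/(d-1)}(B)}\le C|\mathrm Ev|(B)$.

Given $u\colon\Omega\to\R^d$ measurable, $\xi\in\Sn$ and $y\in\xi^\perp$, consider the slice $t\mapsto u(y+t\xi)\cdot\xi$. If it is in $BV_{\rm loc}$, let $(\hmu_u)^\xi_y$ be its variation measure, with every atom truncated at $1$. Following~\cite{DM13}, $u\in GBD(\Omega)$ if for every $\xi$ almost all slices are in $BV_{\rm loc}$, and there is a finite measure $\mu$ such that
\[
\int_{\xi^\perp}(\hmu_u)^\xi_y(\{t:y+t\xi\in E\})\dd\hn(y)\le\mu(E)\quad\text{for all }\xi\in\Sn\text{ and all Borel }E\subset\Omega.
\]
The least such $\mu$ is $\hmu_u$. If almost all slices are in $SBV_{\rm loc}$, then $u\in GSBD(\Omega)$.

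For a Borel function $u\colon\R^d\to\R^d$ we set
\[
g(y,z):=(u(z)-u(y))\cdot\frac{z-y}{|z-y|},\qquad\rho(y,z):=|g(y,z)|\wedge1.
\]
The function $g$ is symmetric, and does not change if a rigid motion is subtracted from $u$. It is \emph{additive}: $g(y,p)=g(y,z)+g(z,p)$ if $z$ lies between $y$ and $p$. If $u$ is as in Theorem~\ref{thm:dec}, and is extended by $0$ outside $\Omega$, then
\begin{equation}\label{eq:H}
\int_{\R^d}\rho(y,y+h\xi)\dd y\le h\Lambda\quad\text{for all }h>0,\ \xi\in\Sn.
\end{equation}
Indeed, the segments $[y,y+h\xi]$ contained in $\Omega$ contribute at most $h\hmu_u(\Omega)$, and those meeting $\partial\Omega$ at most $h\hn(\partial\Omega)$.

For $j\ge0$ let $\D_j$ be the family of half-open dyadic cubes of side $r_j:=2^{-j}$, and let $\D:=\bigcup_j\D_j$. A cube $Q$ has center $x_Q$ and side $\ell(Q)$, and $Q^*:=B(x_Q,d\,\ell(Q))$. The cube of $\D_j$ containing $x$ is $Q_j(x)$, so that $B(x,r_j)\subset Q_j(x)^*$. For $\delta\colon\D\to[0,\infty)$ we set
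\[
\|\delta\|_\D:=\sum_{Q\in\D}\delta(Q)\ell(Q)^{d-1}.
\]
The next lemma holds also for translated and dilated grids.

\begin{lemma}\label{le:cut}
Given $\delta$, there is $\mathcal S\subset\D$ with $\sum_{S\in\mathcal S}\ell(S)^{d-1}\le\|\delta\|_\D$ such that $\sum_{j=m}^n\delta(Q_j(x))<1$ whenever none of the cubes $Q_m(x),\dots,Q_n(x)$ belongs to $\mathcal S$.
\end{lemma}

\begin{proof}
Let $\Sigma(Q):=\sum_{R\supseteq Q}\delta(R)$ and $I_Q:=(\Sigma(Q)-\delta(Q),\Sigma(Q)]$. For $s\in[0,1)$, select $Q$ if $I_Q$ meets $s+\Z$. This happens for a set of $s$ of measure at most $\delta(Q)$, so some $s$ gives the required sum. Consecutive cubes have adjacent intervals, and a half-open interval which misses $s+\Z$ has length less than $1$.
\end{proof}

\subsection{Rigidity in $GBD$}\label{sec:rigidity}
The following quantity measures how often $u$ varies on two consecutive segments of a line. For $A\ge1$ let
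\[
\gamma_A(x,r):=\frac1{r^{d+2}}\int_{B(x,Ar)}\int_{\Sn}\int_0^{Ar}\!\!\int_0^{Ar}\rho(y-s\xi,y)\,\rho(y,y+t\xi)\dd s\dd t\dd\xi\dd y,
\]
and let $\gamma_A(Q):=\gamma_A(x_Q,\ell(Q))$.

\begin{lemma}\label{le:carleson}
If \eqref{eq:H} holds, then $\|\gamma_A\|_\D\le C_A\Lambda$.
\end{lemma}

\begin{proof}
Let $\phi(t):=1-e^{-|t|}$. Then $\phi(s)\phi(t)\le\phi(s)+\phi(t)-\phi(s+t)$ and $\phi(g)\le\rho\le2\phi(g)$. Fix $\xi$ and set $H(h):=h^{-1}\int\phi(g(y,y+h\xi))\dd y\in[0,\Lambda]$. By additivity, for $\alpha\in(0,1)$,
\[
\int\rho(y-\alpha h\xi,y)\rho(y,y+(1-\alpha)h\xi)\dd y\le4h\big[\alpha H(\alpha h)+(1-\alpha)H((1-\alpha)h)-H(h)\big].
\]
For all $0<h_0<h_1$ we have $\int_{h_0}^{h_1}(H(\alpha h)-H(h))\frac{\mathrm dh}h\le\Lambda\log\frac1\alpha$. Integrating against $h^{-2}\dd h\dd\alpha$, we get
\[
\int_{\R^d}\int_0^\infty\!\!\int_0^\infty\frac{\rho(y-s\xi,y)\rho(y,y+t\xi)}{(s+t)^3}\dd s\dd t\dd y\le4\Lambda\log2.
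\]
To conclude, note that the balls $B(x_Q,Ar_j)$, $Q\in\D_j$, have overlap at most $C_A$, and that the sum of $r_j^{-3}$ over $2Ar_j\ge s+t$ is at most $C_A(s+t)^{-3}$.
\end{proof}

In the rest of this section $u$ is any Borel function and $B=B(x,r)$. The first lemma is a variant of the simplex argument of~\cite{CCF}.

\begin{lemma}\label{le:simplex}
There is $C_0\ge2$ with the following property. Let $E\subset B$ be measurable and contain a ball of radius $r/4$, and let $t\ge0$, $\e>0$. If $N:=\{(y,z)\in E\times E:|g(y,z)|>t\}$ has measure at most $\e|B|^2$, then $|\{|u-a|>C_0t\}\cap E|\le C_0\e|B|$ for some $a\in\Rig$.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and that $\e$ is small. Fix $d+1$ balls of radius $c$ in $E$ such that points $z_0,\dots,z_d$, taken one in each ball, always form a uniformly nondegenerate simplex. By Chebyshev's inequality we can choose them so that $(z_i,z_l)\notin N$ for $i\ne l$, and so that the sections $N_i:=\{y:(y,z_i)\in N\}$ have measure at most $C\e$.

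Let $b$ be the affine map with $b(z_i)=u(z_i)$. Then $|e(b)(z_i-z_l)\cdot(z_i-z_l)|\le2t$, hence $|e(b)|\le Ct$. For $y\in E\sm\bigcup_iN_i$ it follows that $|(u(y)-b(y))\cdot(y-z_i)|\le Ct$ for all $i$. Taking differences gives $|u(y)-b(y)|\le Ct$. We take $a(y):=b(y)-e(b)(y-x)$.
\end{proof}

\begin{lemma}\label{le:junk}
There are $\eta_0\in(0,2^{-d-2})$ and $C_2\ge1$ such that, if $a\in\Rig$, $\tau>0$ and $|\{|u-a|>\tau\}\cap B|\le\eta_0|B|$, then
\[
\big|\{|u-a|>C_2\tau\}\cap\tfrac12B\big|\le C(\tau\wedge1)^{-2}\gamma_1(x,r)\,r^d.
\]
\end{lemma}

\begin{proof}
Let $y\in\frac12B$ with $|(u-a)(y)|>C_2\tau$, and choose $(\xi,s,t)$ uniformly in $\Sn\times(r/4,r/2)^2$. With probability at least $1-C\eta_0$ we have $|u-a|\le\tau$ at both $y-s\xi$ and $y+t\xi$. If $C_2$ is large, then $|\xi\cdot(u-a)(y)|>2\tau$ with probability at least $3/4$. For small $\eta_0$ we get $\rho(y-s\xi,y)\rho(y,y+t\xi)\ge(\tau\wedge1)^2$ with probability at least $1/2$. Now integrate in $y$.
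\end{proof}

In the next result, it is essential that the error in (ii) is linear in $\gamma_A$.

\begin{theorem}\label{th:dich}
For every $\eta\in(0,1)$ there is $A=A(d,\eta)\ge1$ such that, if $A\gamma_A(x,r)\le1$, then at least one of the following holds.
\begin{itemize}
\item[(i)] There is $a\in\Rig$ such that $|u-a|\le1$ on $\frac12B$, except on a set of measure at most $\eta|B|$.
\item[(ii)] There are $a^\pm\in\Rig$ and complementary half-spaces $H^\pm$, whose boundary meets $\frac12\overline B$, such that $|u-a^\pm|\le A\gamma_A(x,r)$ on $B\cap H^\pm$, except on a set of total measure at most $\eta|B|$.
\end{itemize}
\end{theorem}

\begin{proof}
By scaling we take $B=B(0,1)$. Suppose that for every integer $A=k$ there is a counterexample $u_k$, with associated functions $g_k$, $\rho_k$. Denote by $\gamma^k\le1/k$ the value of $\gamma_k(0,1)$ for $u_k$. Let $t_k:=k^{-1/3}$, so that $\gamma^k/t_k^2\to0$. We call a pair $(y,z)$ \emph{bad} if $|g_k(y,z)|>2t_k$.

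\emph{Step 1: there are few short bad pairs.} Fix $0<s<R$. Given an oriented line $L$, let $m_k(L)$ be the two-dimensional measure of the set of bad pairs in $L\cap B(0,R)$ with $y<z<y+s$. Consider two such pairs $(y,z)$ and $(y',z')$. Those with $|y-y'|<s$ form a set of measure at most $2s^2m_k(L)$. If instead $y'\ge y+s$, additivity shows that $|g_k(z,y')|$ or $|g_k(z,z')|$ exceeds $t_k$. Hence
\[
m_k(L)^2\le2s^2m_k(L)+\frac{C_R}{t_k^2}\,\Theta_k(L),\qquad\Theta_k(L):=\iiint_{y<z<p}\rho_k(y,z)\rho_k(z,p),
\]
where the integral is over triples in $L\cap B(0,R)$. Thus $m_k\le2s^2+C_Rt_k^{-1}\Theta_k^{1/2}$. The integral of $\Theta_k$ over all lines is at most $\gamma^k$ for $k\ge2R$. By the Cauchy--Schwarz inequality and polar coordinates, the bad pairs in $B(0,R)$ with $|y-z|<s$ have $2d$-dimensional measure at most $C_Rs^{d+1}+o(1)$ as $k\to\infty$.

\emph{Step 2: rigid regions.} Passing to a subsequence, we may assume that for each $Q\in\D$ the condition
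\[
\text{the bad pairs in }Q^*\text{ have measure at most }\eta_0|Q^*|^2/C_0
\]
holds for all large $k$, or fails for all large $k$. By Step~1, for large $j$ it fails for at most $C_Rr_j^{1-d}$ cubes of $\D_j$ contained in $B(0,R/2)$. So the union $U$ of the interiors of the cubes for which it holds has full measure in $\R^d$. For each of these cubes, Lemmas~\ref{le:simplex} and~\ref{le:junk} give $a^Q_k\in\Rig$ with $u_k-a^Q_k\to0$ in measure on $Q$.

Along a further subsequence these convergences hold a.e. We may also assume that each difference $a_k^{Q'}-a_k^Q$ either tends to $0$, or stays away from $0$ and converges after normalization. The first alternative is an equivalence relation, and it holds for cubes which overlap. So $U$ splits into disjoint open sets, which we call \emph{classes}. Let $y\in Q$ and $z\in Q'$ be in different classes, and let $\xi=(z-y)/|z-y|$. For a.e.\ such pair,
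\[
g_k(y,z)=\xi\cdot(a_k^{Q'}-a_k^Q)(y)+o(1).
\]
A nonzero $a\in\Rig$ satisfies $\xi\cdot a(y)\ne0$ for a.e.\ $(y,\xi)$. Therefore
\begin{equation}\label{eq:sep}
\liminf_k\rho_k(y,z)>0\quad\text{for a.e.\ pair }(y,z)\text{ in different classes.}
\end{equation}

\emph{Step 3: there is one class, or there are two half-spaces.} Consider the parameters $(y,\xi,s,t)$ for which $y$, $y-s\xi$, $y+t\xi$ are in $U$, and the class of $y$ contains neither of the other two points. They form an open set. This set is negligible by \eqref{eq:sep}, Fatou's lemma and $\gamma^k\to0$, so it is empty.

Hence, if $S$ is a union of classes, every point of $U$ lying between two points of $S$ belongs to $S$. Since $S$ is open and $U$ is dense, $\overline S$ is convex. If $\emptyset\ne S\ne U$, the convex sets $\overline S$ and $\overline{U\sm S}$ cover $\R^d$ and have negligible intersection, so they are complementary half-spaces. The convex hull of two half-spaces with disjoint interiors is $\R^d$. So there are at most two classes.

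\emph{Step 4: conclusion.} If one class covers almost all of $\frac12B$, then (i) holds for large $k$, a contradiction. So the classes are two half-spaces $H^\pm$, up to null sets, whose boundary meets $\frac12\overline B$. For $y,z\in B$ set
\[
w_k(y,z):=\int_0^k\rho_k\Big(y,\,y+t\frac{y-z}{|y-z|}\Big)\dd t,\qquad W_k(y,z):=w_k(y,z)+w_k(z,y).
\]
In polar coordinates we find $\int_{B\times B}\rho_kW_k\le2^d\gamma^k$.

Let $E:=B\cap H^+$. Almost every line through two points of $E$ enters $H^-$. Thus $\liminf_kW_k>0$ a.e.\ in $E\times E$, by \eqref{eq:sep} and Fatou's lemma. Given $\e>0$, there is then $\kappa>0$ such that $\{W_k<\kappa\}\cap(E\times E)$ has measure at most $\e$ for large $k$. With $t:=k\gamma^k/C_0<1$, Chebyshev's inequality gives
\[
|\{(y,z)\in E\times E:|g_k(y,z)|>t\}|\le\e+\frac{2^dC_0}{\kappa k},
\]
and this is true also when $\gamma^k=0$. The same holds for $B\cap H^-$. Both sets contain a ball of radius $1/4$. If $\e$ is small, Lemma~\ref{le:simplex} yields (ii) for large $k$, a contradiction.
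\end{proof}

\section{Proof of the decomposition theorem}\label{sec:dec}

In this section $u\colon\R^d\to\R^d$ is a Borel function which satisfies \eqref{eq:H} and vanishes outside a set of finite measure. We prove \eqref{eq:deca} and \eqref{eq:decb} with $\R^d$ in place of $\Omega$. Theorem~\ref{thm:dec} then follows by restriction. We fix the dimensional constants
\[
K:=4C_1+4,\qquad M:=2C_2K,\qquad\eta:=(8d)^{-d}\eta_0,\qquad A:=A(d,\eta).
\]
The statement is invariant under the change $u\mapsto u(R\,\cdot)$, so we may assume that
\begin{equation}\label{eq:small}
|\{u\ne0\}|\le\eta|B(0,1)|.
\end{equation}

\subsection{Strain measures at a given scale}
The function $u$ need not have a distributional strain. We replace the strain by a sequence of measures. (A single measure, with a different purpose, is constructed in~\cite{DMD}.) We write $\|F\|$ for the total mass of a measure, and $\Psi_{x,j}(y):=\Psi((y-x)/r_j)$.

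\begin{lemma}\label{le:F}
There are $\M$-valued measures $F_j$, $j\ge0$, with
\begin{equation}\label{eq:Fbound}
\sup_j\|F_j\|+\sum_j\|F_j-F_{j+1}\|\le C\Lambda,
\end{equation}
and with the following property. Let $B=B(x,r_j)$, $a\in\Rig$ and $Z\subset\frac12B$ be such that $|u-a|\le M/2$ on $\frac12B\sm Z$. Let $\tilde u$ be equal to $u$ on $\frac12B\sm Z$ and to $a$ elsewhere. Then for all $\Psi\in C^\infty_c(B(0,\frac14);\M)$
\begin{equation}\label{eq:Ftest}
\Big|r_j^{1-d}\int\Psi_{x,j}:\mathrm dF_j+\int\dive\Psi(z)\cdot\tilde u(x+r_jz)\dd z\Big|\le C\|\Psi\|_{C^2}\frac{|Z|}{r_j^d}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\xi\in V$. Let $\tau(s):=(-M)\vee s\wedge M$ and $h_k:=r_k/4$, and define
\[
f_k(y):=\frac{\tau\big(g(y-\frac{h_k}2\xi,\,y+\frac{h_k}2\xi)\big)}{h_k},\qquad\mathsf A_k\varphi(y):=\frac{\varphi(y+\frac{h_k}4\xi)+\varphi(y-\frac{h_k}4\xi)}2,
\]
and $e_k:=f_k-\mathsf A_kf_{k+1}$. By \eqref{eq:H}, $\|f_k\|_{L^1}\le M\Lambda$. The positive and negative parts of $\tau$ are subadditive, hence
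\[
|\tau(s+t)-\tau(s)-\tau(t)|\le|\tau(s)|+|\tau(t)|-|\tau(s+t)|.
\]
By additivity of $g$, this gives $\|e_k\|_{L^1}\le\|f_{k+1}\|_{L^1}-\|f_k\|_{L^1}$, so that $\sum_k\|e_k\|_{L^1}\le M\Lambda$. Let $f_\infty$ be a weak$^*$ cluster point of $(f_k)_k$ in the space of measures. We define $F_j$ by
\[
F_j\xi\cdot\xi:=f_\infty+\sum_{k\ge j}e_k\quad\text{for each }\xi\in V.
\]
Then \eqref{eq:Fbound} holds.

It is enough to prove \eqref{eq:Ftest} when $\Psi_{x,j}=\varphi\,\xi\otimes\xi$ with $\xi\in V$. For $n>j$,
\[
\int\varphi\Big(f_n+\sum_{k=j}^{n-1}e_k\Big)=\int\varphi f_j+\sum_{k=j}^{n-1}\int(\varphi-\mathsf A_k\varphi)f_{k+1}.
\]
Let $w:=\tilde u-a$ and $\tilde f_k(y):=\xi\cdot\big(w(y+\frac{h_k}2\xi)-w(y-\frac{h_k}2\xi)\big)/h_k$. The same identity holds for $\tilde f_k$, with $e_k$ replaced by $0$. Moreover $\tilde f_n\to\partial_\xi(w\cdot\xi)$ as distributions.

Since $|w|\le M/2$, we have $f_k(y)=\tilde f_k(y)$ when both points $y\pm\frac{h_k}2\xi$ are in $\frac12B\sm Z$. So $\|f_k-\tilde f_k\|_{L^1(\frac38B)}\le4M|Z|/h_k$ for $k\ge j$. The functions $\varphi-\mathsf A_k\varphi$ are supported in $\frac38B$ and bounded by $C4^{j-k}\|\Psi\|_{C^2}$. Thus the two right-hand sides differ by at most $C\|\Psi\|_{C^2}|Z|/r_j$. We let $n\to\infty$ along the subsequence defining $f_\infty$, and observe that $\dive\Psi$ is orthogonal to $\Rig$.
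\end{proof}

\subsection{Following the direction of the strain}
Fix $\e\in(0,\frac1{10})$, depending only on $d$, such that every $\lambda\in\M$ with $|\lambda|\ge\frac12$ satisfies $|\lambda\xi\cdot\xi|>10\e$ for some $\xi\in V$. For $Q\in\D_j$, let $\mathcal L(Q)$ be the set of maps $\Theta\colon\R^d\to\M$ which vanish outside $Q^*$ and have $\Lip\Theta\le1/r_j$. These maps satisfy $|\Theta|\le d$. The amount of strain which is visible in $Q$ is
\[
\V(Q):=r_j^{1-d}\sup_{\Theta\in\mathcal L(Q)}\int\Theta:\mathrm dF_j.
\]

\begin{lemma}\label{le:polar}
There are $\delta_0\colon\D\to[0,\infty)$ with $\|\delta_0\|_\D\le C\Lambda$, and maps $\lambda_j\colon\R^d\to\M$ with $|\lambda_j|\le2$, such that for all $x\in Q\in\D_j$:
\begin{itemize}
\item[(a)] if $\Theta\in\mathcal L(Q)$ and $\Theta(y):\lambda_j(x)\ge5\e|\Theta(y)|$ for all $y$, then $r_j^{1-d}\int\Theta:\mathrm dF_j\ge-\delta_0(Q)$;
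\item[(b)] if $|\lambda_j(x)|\le\frac12$, then $\V(Q)\le\delta_0(Q)$;
\item[(c)] $|\lambda_j(x)-\lambda_{j-1}(x)|\,\V(Q)\le\delta_0(Q)$, if $j\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: extremal fields.} Let $L:=\e/(8d)$ and
\[
\mathcal K(j,k):=\max\Big\{\int X:\mathrm dF_j\ :\ X\colon\R^d\to\M,\ |X|\le1,\ \Lip X\le L/r_k\Big\}.
\]
The maximum exists by Ascoli's theorem. Let $X_j$ be a maximizer for $\mathcal K(j,j)$, and let $D_j:=\mathcal K(j,j+2)-\mathcal K(j,j)\ge0$. Since $\mathcal K(j,j+2)\le\mathcal K(j+2,j+2)+\|F_j-F_{j+2}\|$, the bound \eqref{eq:Fbound} gives $\sum_jD_j\le C\Lambda$. By definition,
\begin{equation}\label{eq:comp1}
|X_j+\Xi|\le1,\quad\Lip\Xi\le3L/r_j\quad\Longrightarrow\quad\int\Xi:\mathrm dF_j\le D_j.
\end{equation}

\emph{Step 2: the play operator.} Set $Y_{-1}:=0$. Let $Y_j(y)$ be the point of the closed ball $\overline B(X_j(y),\e)\subset\M$ which is nearest to $Y_{j-1}(y)$, and let $\Delta_j:=Y_j-Y_{j-1}$. If $\Pi$ is the projection onto $\overline B(0,\e)$, then
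\[
Y_j=X_j+\Pi(Y_{j-1}-X_j),\qquad\Delta_j=(\mathrm{Id}-\Pi)(X_j-Y_{j-1}).
\]
Both $\Pi$ and $\mathrm{Id}-\Pi$ are $1$-Lipschitz. So $Y_j$ is a $1$-Lipschitz function of each of $X_j$ and $Y_{j-1}$. By induction $|Y_j|\le1$, $\Lip Y_j\le2L/r_j$ and $\Lip\Delta_j\le2L/r_j$.

Where $\Delta_j\ne0$, we have $\Delta_j=t(X_j-Y_{j-1})$ with $t\in(0,1)$, and $|X_j-Y_{j-1}|>\e$. Hence
\[
|X_j-\tfrac12\Delta_j|^2\le1-\tfrac t2(1-\tfrac t2)|X_j-Y_{j-1}|^2\le1-\tfrac\e4|\Delta_j|,
\]
and $|X_j-\frac12\Delta_j|\le1-\frac\e8|\Delta_j|$ everywhere. Applying \eqref{eq:comp1} to $\Xi-\frac12\Delta_j$, we obtain
\begin{equation}\label{eq:comp2}
|\Xi|\le\tfrac\e8|\Delta_j|,\quad\Lip\Xi\le L/r_j\quad\Longrightarrow\quad\int\Xi:\mathrm dF_j\le D'_j:=D_j+\frac12\int\Delta_j:\mathrm dF_j.
\end{equation}
In particular $D_j'\ge0$. Summing by parts and using \eqref{eq:Fbound}, we find $\sum_jD'_j\le C\Lambda$.

\emph{Step 3: definition of $\lambda_j$.} We take the increment $\Delta_i(x)$ into account only from the scale at which it is nearly constant around $x$. Let $k(i,x)$ be the least $k\ge i$ such that $|\Delta_i(x)|\ge\e2^{i-k}$, with $k(i,x)=\infty$ if $\Delta_i(x)=0$. Set
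\[
\lambda_j(x):=\sum_{i\,:\,k(i,x)\le j}\Delta_i(x).
\]
Then $|\lambda_j-Y_j|\le\sum_{i\le j}\e2^{i-j}\le2\e$. So $|\lambda_j|\le2$, and
\begin{equation}\label{eq:close}
|\lambda_j(x)-X_j(y)|\le4\e\quad\text{for }x\in Q\in\D_j,\ y\in Q^*.
\end{equation}

\emph{Step 4: proof of \textup{(a)} and \textup{(b)}.} For $Q\in\D_j$, let $\delta_a(Q)$ be the supremum of $-r_j^{1-d}\int\Theta:\mathrm dF_j$ over the $\Theta\in\mathcal L(Q)$ such that $\Theta:X_j\ge\e|\Theta|$. Take such a $\Theta_Q$ for finitely many $Q\in\D_j$. The balls $Q^*$ have bounded overlap, so $\Xi=-c\sum_Q\Theta_Q$ is admissible in \eqref{eq:comp1} if $c$ is small. Hence $\sum_{Q\in\D_j}\delta_a(Q)r_j^{d-1}\le CD_j$. By \eqref{eq:close}, (a) holds with $\delta_a$.

Let $\delta_b(Q):=\V(Q)$ if $|X_j|\le\frac9{10}$ on $Q^*$, and $\delta_b(Q):=0$ otherwise. On cubes of the first kind, $\Xi=c\sum_Q\Theta_Q$ is admissible for arbitrary $\Theta_Q\in\mathcal L(Q)$. So $\sum_{Q\in\D_j}\delta_b(Q)r_j^{d-1}\le CD_j$, and (b) holds with $\delta_b$ by \eqref{eq:close}.

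\emph{Step 5: proof of \textup{(c)}.} Let $\mathcal W_i$ be the family of the cubes $Q\in\D_k$, $k\ge i$, which contain a point $x$ with $k(i,x)=k$. At such a point $\e2^{i-k}\le|\Delta_i(x)|\le2^{1+i-k}$. The oscillation of $\Delta_i$ on $Q^*$ is at most $4dL2^{i-k}=\frac\e22^{i-k}$. Thus
\[
\tfrac\e22^{i-k}\le|\Delta_i|\le3\cdot2^{i-k}\quad\text{on }Q^*.
\]
It follows that the balls $Q^*$, $Q\in\mathcal W_i$, have bounded overlap. It also follows that every finite sum $\Xi=c\sum_{Q\in\mathcal W_i}(\ell(Q)/r_i)\Theta_Q$, with $\Theta_Q\in\mathcal L(Q)$, is admissible in \eqref{eq:comp2} at level $i$. Replacing $F_i$ by $F_k$ in the terms with $Q\in\D_k$, we get
\[
\sum_{Q\in\mathcal W_i}\frac{\ell(Q)}{r_i}\V(Q)\ell(Q)^{d-1}\le CD'_i+C\sum_{k>i}2^{i-k}\|F_k-F_i\|.
\]
The sum over $i$ of the right-hand side is at most $C\Lambda$, by \eqref{eq:Fbound}. So the function $\delta_c(Q):=2\V(Q)\sum_{i:Q\in\mathcal W_i}\ell(Q)/r_i$ has $\|\delta_c\|_\D\le C\Lambda$. It satisfies (c), because $\lambda_j(x)-\lambda_{j-1}(x)$ is the sum of the $\Delta_i(x)$ with $k(i,x)=j$. We take $\delta_0:=\delta_a+\delta_b+\delta_c$.
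\end{proof}

\subsection{Drift of the rigid motions}
We need a classical fact. If $\zeta\in C^\infty_c(B;\R^d)$ is orthogonal to $\Rig$, with $B$ a ball, then
\begin{equation}\label{eq:div}
\zeta=-\dive\Psi\quad\text{for some }\Psi\in C^\infty_c(B;\M).
\end{equation}
Indeed, a test function with zero mean is the divergence of a test field. So $-\zeta_i=\partial_jP_{ij}$, with summation over repeated indices. The skew part of $P$ has zero mean, since $\zeta$ is orthogonal to rotations. It can thus be written as $\partial_kR_{ijk}$ with $R_{ijk}=-R_{jik}$. Then $\Psi_{ij}:=\frac12(P_{ij}+P_{ji})+\partial_k(R_{ikj}+R_{jki})$ satisfies \eqref{eq:div}.

From now on, given a point $x$, we write $B_j:=B(x,r_j)$ and $Q_j:=Q_j(x)$.

\begin{proposition}\label{pr:drift}
Let $\delta_1:=\delta_0+\gamma_{2d}$, let $x$ be a point of approximate continuity of $u$, and let $m\ge0$. Assume that for every $j\ge m$ there is $a_j\in\Rig$ with $|\{|u-a_j|>K\}\cap B_j|\le\eta_0|B_j|$. Then
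\[
|u(x)-a_m(x)|\le C+C\sum_{j\ge m}\delta_1(Q_j).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: averages.} Let $Z_j:=\{|u-a_j|>M/2\}\cap\frac12B_j$ and $z_j:=|Z_j|/r_j^d$. By Lemma~\ref{le:junk}, $z_j\le C\gamma_{2d}(Q_j)$. Let $\tilde u_j$ be the function of Lemma~\ref{le:F} associated with $a_j$ and $Z_j$. For $\zeta\in C^\infty_c(B(0,\frac14);\R^d)$ set
\[
\langle\zeta\rangle_j:=\int\zeta(z)\cdot\tilde u_j(x+r_jz)\dd z,\qquad\zeta^\flat(z):=2^d\zeta(2z).
\]
Only finitely many test functions will be used, and they depend only on $d$. By \eqref{eq:remez}, $\|a_j-a_{j+1}\|_{B_{j+1}}\le C$. So on $\frac12B_{j+1}$ the difference $\tilde u_j-\tilde u_{j+1}$ is bounded by $C$, and it vanishes outside $Z_j\cup Z_{j+1}$. Hence
\begin{equation}\label{eq:shift}
|\langle\zeta\rangle_{j+1}-\langle\zeta^\flat\rangle_j|\le C(z_j+z_{j+1}).
\end{equation}
If $\zeta$ is orthogonal to $\Rig$, then \eqref{eq:div}, \eqref{eq:Ftest} and $|\tilde u_j-a_j|\le M/2$ give
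\begin{equation}\label{eq:orth}
|\langle\zeta\rangle_j|\le C\min\{1,\V(Q_j)+z_j\}.
\end{equation}

Fix a radial $\phi_0\in C^\infty_c(B(0,\frac14))$ with integral $1$, and define $b_j\in\R^d$ by $b_j\cdot p=\langle\phi_0p\rangle_j$ for $p\in\R^d$. Then $|b_j-a_j(x)|\le C$. By approximate continuity and \eqref{eq:remez}, $|a_j(x)-u(x)|\le C$ for large $j$. Setting $\beta_j:=\delta_0(Q_j)+z_j+z_{j+1}$, it is therefore enough to show that
\begin{equation}\label{eq:goal}
|b_n-b_m|\le C+C\sum_{j\ge m}\beta_j\quad\text{for all }n>m.
\end{equation}

Take a Lipschitz partition of unity $\pi_0$, $(\pi_{\xi,s})_{\xi\in V,s=\pm1}$ on $\{\lambda\in\M:|\lambda|\le2\}$, subordinate to the open sets $\{|\lambda|<\frac12\}$ and $\{s\lambda\xi\cdot\xi>10\e\}$. We split each increment $b_{j+1}-b_j$ by means of these functions, evaluated at $\lambda_j:=\lambda_j(x)$. Since $\phi_0p-(\phi_0p)^\flat$ is orthogonal to $\Rig$, \eqref{eq:shift}, \eqref{eq:orth} and Lemma~\ref{le:polar}(b) give
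\begin{equation}\label{eq:pi0}
\pi_0(\lambda_j)|b_{j+1}-b_j|\le C\beta_j.
\end{equation}

\emph{Step 2: monotonicity on cones.} Fix $(\xi,s)$ and set $p_j:=\pi_{\xi,s}(\lambda_j)$. Let $\psi\in C^\infty(\Sn)$ be nonnegative and supported in $\{|\omega-\xi|\le\e\}$, and let $\bar\omega:=\int\psi(\omega)\omega\dd\omega$. Let $\phi_1\in C^\infty_c((\frac18,\frac14))$ be nonnegative with integral $1$. Define $\zeta^\pm\in C^\infty_c(B(0,\frac14);\R^d)$ by
\[
\int\zeta^\pm\cdot f\dd z=\int\phi_1(t)\int_{\Sn}\psi(\omega)\,\omega\cdot f(\pm t\omega)\dd\omega\dd t,
\]
and set $m^\pm_j:=\langle\zeta^\pm\rangle_j$ and $R^\pm_j:=m_j^\pm-\bar\omega\cdot b_j$. For $f\in\Rig$ one has $\omega\cdot f(\pm t\omega)=\omega\cdot f(0)$. So $\zeta^\pm-\phi_0\bar\omega$ is orthogonal to $\Rig$, and by \eqref{eq:orth}
\begin{equation}\label{eq:R}
|R_j^\pm|\le C\min\{1,\V(Q_j)+z_j\}.
\end{equation}
For smooth $f$ one has $\frac{\mathrm d}{\mathrm dt}\,\omega\cdot f(\pm t\omega)=\pm e(f)(\pm t\omega)\omega\cdot\omega$. Integrating between $t/2$ and $t$, we find
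\[
\zeta^\pm-(\zeta^\pm)^\flat=\mp\dive\Psi^\pm,\qquad\Psi^\pm(\pm t\omega):=t^{1-d}\Big(\int_t^{2t}\phi_1\Big)\psi(\omega)\,\omega\otimes\omega.
\]
Note that $\Psi^\pm\in C^\infty_c(B(0,\frac14);\M)$.

Suppose that $p_j>0$. Then $s\lambda_j\omega\cdot\omega\ge5\e$ on the support of $\psi$, so that $s\Psi^\pm:\lambda_j\ge5\e|\Psi^\pm|$. Lemma~\ref{le:polar}(a) applies to a fixed positive multiple of $s\Psi^\pm_{x,j}$. Together with \eqref{eq:Ftest} and \eqref{eq:shift}, it gives
\[
s(m^+_j-m^+_{j+1})\ge-C\beta_j,\qquad s(m^-_{j+1}-m^-_j)\ge-C\beta_j.
\]
Thus the averages on the two opposite cones bound the increment of $b_j$ from opposite sides:
\begin{equation}\label{eq:two}
-C\beta_j-s(R^-_{j+1}-R^-_j)\le s\,\bar\omega\cdot(b_{j+1}-b_j)\le C\beta_j-s(R^+_{j+1}-R^+_j).
\end{equation}

\emph{Step 3: summation.} By \eqref{eq:R} and Lemma~\ref{le:polar}(c),
\[
\Big|\sum_{j=m}^{n-1}p_j(R^\pm_{j+1}-R^\pm_j)\Big|\le|R^\pm_m|+|R^\pm_n|+\sum_{j=m+1}^{n-1}|p_j-p_{j-1}||R^\pm_j|\le C+C\sum_{j\ge m}\beta_j.
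\]
We multiply \eqref{eq:two} by $p_j$ and sum. This shows that $|\bar\omega\cdot\sum_{j=m}^{n-1}p_j(b_{j+1}-b_j)|$ is bounded by the right-hand side of \eqref{eq:goal}. We use this for $d$ functions $\psi$ whose vectors $\bar\omega$ are linearly independent. Summing over $(\xi,s)$ and adding \eqref{eq:pi0}, we obtain \eqref{eq:goal}.
\end{proof}

\subsection{Construction of a partition}\label{sec:partition}
Set $\delta:=\delta_1+2C_1A\gamma_{2dA}$. By Lemmas~\ref{le:carleson} and~\ref{le:polar}, $\|\delta\|_\D\le C\Lambda$. To every $T\in\D$ we attach two \emph{labels} $a^1_T,a^2_T\in\Rig$. If $T\in\D_0$ or $\delta(T)>1$, both labels are $0$. Otherwise Theorem~\ref{th:dich} applies to the ball $2T^*$, and the labels are $a,a$ in case (i) and $a^+,a^-$ in case (ii). Recalling \eqref{eq:small}, whenever $\delta(T)\le1$ we have
\begin{equation}\label{eq:labels}
\big|\{\min_l|u-a^l_T|>1\}\cap T^*\big|\le\eta|2T^*|.
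\end{equation}

\begin{proposition}\label{pr:chain}
There is $C_3$ such that, if $x\in T\in\D_m$ is a point of approximate continuity of $u$ and $\sum_{j\ge m}\delta(Q_j)\le1$, then $\min_l|u(x)-a^l_T(x)|\le C_3$.
\end{proposition}

\begin{proof}
Let $\e_j:=A\gamma_A(x,r_j)$. Then $2C_1\sum_{j\ge m}\e_j\le1$, and Theorem~\ref{th:dich} applies to every $B_j$, $j\ge m$. In case (ii) we denote the resulting objects by $a^\pm_j$, $H^\pm_j$, and we note that $|B_j\cap H_j^\pm|\ge4^{-d}|B_j|$. In each use of \eqref{eq:remez} below, the exceptional sets occupy at most a fraction $\frac124^{-d}$ of the ball concerned, by the choice of $\eta$.

We call a level $j\ge m$ \emph{tame} if there is $\tilde a_j\in\Rig$ with $|\{|u-\tilde a_j|>K\}\cap B_{j+1}|\le\eta|B_j|$. All large $j$ are tame. If all levels are tame, then $|u(x)-\tilde a_m(x)|\le C$ by Proposition~\ref{pr:drift}, used from level $m+1$. By \eqref{eq:labels} and \eqref{eq:remez}, $\tilde a_m$ is within $C$ of a label of $T$ on $B_{m+1}$, and we are done.

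Otherwise, let $n$ be the last level which is not tame. Then (ii) holds at level $n$, and $\|a^+_n-a^-_n\|_{B_n}>K-1$. We claim that (ii) holds at all levels $j\in[m,n]$ and that, after possibly exchanging signs,
\begin{equation}\label{eq:link}
\|a^\pm_j-a^\pm_{j+1}\|_{B_{j+1}}\le C_1(\e_j+\e_{j+1})\quad\text{for }m\le j<n.
\end{equation}
Assume that this is known from level $j+1$ to level $n$. Then $\|a^\pm_{j+1}-a^\pm_n\|_{B_n}\le1$, so
\begin{equation}\label{eq:amp}
\|a^+_{j+1}-a^-_{j+1}\|_{B_{j+1}}>K-3>4C_1.
\end{equation}
If (i) held at level $j$, then \eqref{eq:remez} would give $\|a-a^\pm_{j+1}\|_{B_{j+1}}\le2C_1$ for both signs, which contradicts \eqref{eq:amp}. So (ii) holds at level $j$. After removing the exceptional sets, each of the sets $B_{j+1}\cap H^\pm_{j+1}$ meets one of the half-spaces $H_j^+$, $H_j^-$ in measure at least $4^{-d-1}|B_{j+1}|$. By \eqref{eq:remez}, each $a^\pm_{j+1}$ is within $C_1(\e_j+\e_{j+1})$ of one of $a_j^+$, $a_j^-$ on $B_{j+1}$. They cannot be close to the same one, by \eqref{eq:amp}. This proves the claim.

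We now chain the estimates. Proposition~\ref{pr:drift} gives $|u(x)-\tilde a_{n+1}(x)|\le C$. By \eqref{eq:remez} on $B_{n+2}$, the value $\tilde a_{n+1}(x)$ is within $C$ of $a_n^+(x)$ or of $a_n^-(x)$. By \eqref{eq:link}, $|a^\pm_n(x)-a^\pm_m(x)|\le1$. Finally, by \eqref{eq:labels} and \eqref{eq:remez}, each $a_m^\pm$ is within $2C_1$ of a label of $T$ on $B_m$.
\end{proof}

Let $\mathcal S$ be the family given by Lemma~\ref{le:cut} for $\delta$, and let $\T$ be the family of the dyadic children of its cubes. Then
\begin{equation}\label{eq:pack}
\sum_{T\in\T}\ell(T)^{d-1}\le C\Lambda.
\end{equation}
We set
\[
\Omega_0:=\R^d\sm\bigcup_{T\in\T}T,\qquad\Omega_T:=T\sm\bigcup\{T'\in\T:T'\subsetneq T\}\quad(T\in\T).
\]
By \eqref{eq:pack}, a.e.\ point lies in finitely many cubes of $\T$. So these sets form a partition, up to a null set, and its total perimeter is at most $C\Lambda$. If $x\in\Omega_T$, no cube $Q$ with $x\in Q\subset T$ belongs to $\mathcal S$. If $x\in\Omega_0$, no cube containing $x$ does. By Proposition~\ref{pr:chain},
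\[
|u|\le C_3\ \text{ a.e.\ in }\Omega_0,\qquad\min_l|u-a^l_T|\le C_3\ \text{ a.e.\ in }\Omega_T.
\]

It remains to choose between the two labels. Fix a set $V'$ of $2d-1$ unit vectors, any $d$ of which are linearly independent. We split $\Omega_T$ according to the value of
\[
V'(y):=\{\xi\in V':|\xi\cdot(a^2_T-a^1_T)(y)|>2C_3+1\}.
\]
This amounts to cutting $T$ along boundedly many hyperplanes. So the resulting sets $G$, for all $T$, still have total perimeter at most $C\Lambda$.

If $\#V'(y)<d$ on $G$, then at least $d$ directions are not in $V'(y)$. Hence $|a_T^2-a_T^1|\le C$ on $G$, and we give $G$ the label $a_T^1$.

Otherwise we give the label $a^1_T$ to $G^1:=G\cap\{|u-a^1_T|\le C_3\}$, and the label $a^2_T$ to $G\sm G^1$. Let $\xi\in V'(y)$. For a.e.\ $y$, if $y$ and $y+h\xi$ lie in $G$ and have different labels, then $\rho(y,y+h\xi)=1$. Therefore
\[
|\mathrm D_\xi\chi_{G^1}|(\R^d)\le\Per(G)+\liminf_{h\to0}\frac1h\int_G\rho(y,y+h\xi)\dd y.
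\]
This holds for $d$ independent directions in $V'$. Summing over $G$, Fatou's lemma and \eqref{eq:H} give $\sum_G\Per(G^1)\le C\Lambda$.

We have obtained a Caccioppoli partition $\Pa^0$, which consists of $\Omega_0$ and of two sets $\Omega^1_T$, $\Omega^2_T$ for each $T\in\T$. Let $a^0:=0$ on $\Omega_0$ and $a^0:=a^l_T$ on $\Omega^l_T$. For some $C_4=C_4(d)\ge1$,
\begin{equation}\label{eq:first}
\|u-a^0\|_{L^\infty}\le C_4,\qquad\hn(\partial^*\Pa^0)\le C\Lambda.
\end{equation}

The strain is then controlled as well. Indeed, let $a$ be piecewise rigid on a partition $\Pa$, and let $v:=u-a$ satisfy $|v|\le t$ with $t\ge1$. If $y$ and $y+h\xi$ are in the same set of $\Pa$, then $|\xi\cdot(v(y+h\xi)-v(y))|\le2t\rho(y,y+h\xi)$. The other points $y$ form a set of measure at most $2h\hn(\partial^*\Pa)$. Dividing by $h$, letting $h\to0$ and using the directions $\xi\in V$, we get
\begin{equation}\label{eq:BD}
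|\mathrm E(u-a)|(\R^d)\le Ct\big(\Lambda+\hn(\partial^*\Pa)\big).
\end{equation}
In particular $u-a^0$ has traces on $\partial^*\Pa^0$, which are bounded by $C_4$. Up to an $\hn$-null set, it follows that
\begin{equation}\label{eq:Gamma}
\partial^*\Pa^0\sm\Gamma^0\subset J^1_u,\qquad\text{where }\Gamma^0:=\{x\in\partial^*\Pa^0:|[a^0](x)|\le2C_4+1\}.
\end{equation}

\subsection{Removing the artificial interfaces}
We now merge labels so as to remove most of $\Gamma^0$. Fix an integer $q\ge1$.

\emph{Step 1: short lists of labels.} Let $\D'$ be the grid of the dyadic cubes of side at most $2^q$, translated by a vector in $[0,2^q)^d$. For $T\in\T$, let $\Sigma_T$ be the intersection of $\overline T$ with the boundaries of the cubes of $\D'$ of side $2^q\ell(T)$. The mean of $\hn(\Sigma_T)$ over all translations is $d2^{-q}\ell(T)^{d-1}$. By \eqref{eq:pack}, we can fix the translation so that $\sum_T\hn(\Sigma_T)\le C2^{-q}\Lambda$.

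We say that $T\in\T$ is \emph{attached} to $R\in\D'$ if $\ell(R)=2^q\ell(T)$ and $R\cap T\ne\emptyset$. Let $n(R)$ be the number of cubes attached to $R$. Then $\sum_Rn(R)\ell(R)^{d-1}\le C2^{q(d-1)}\Lambda$. Lemma~\ref{le:cut}, applied to $2^{-qd}n$, gives a family $\mathcal S'\subset\D'$ with $\sum_{S\in\mathcal S'}\ell(S)^{d-1}\le C2^{-q}\Lambda$. Hence
\begin{equation}\label{eq:Sigma}
\hn(\Sigma)\le C2^{-q}\Lambda,\qquad\text{where }\Sigma:=\bigcup_{S\in\mathcal S'}\partial S\cup\bigcup_{T\in\T}\Sigma_T.
\end{equation}
For a.e.\ $x$, let $S(x)$ be the smallest cube of $\mathcal S'$ containing $x$. If no cube of $\mathcal S'$ contains $x$, we set $S(x):=\R^d$, with infinite side. We say that $T\in\T$ is \emph{listed at $x$} in either of the following cases:
\begin{itemize}
\item $T$ is attached to a cube $R$ with $x\in R\subsetneq S(x)$;
\item $2^q\ell(T)\ge\ell(S(x))$, and $\Omega_T$ meets $S(x)$.
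\end{itemize}
Every $T$ is listed at a.e.\ point of $\Omega_T$.

The first case yields at most $2^{qd}$ cubes, by the choice of $\mathcal S'$. The second yields at most $C2^{qd}$ cubes with $\ell(T)\le\ell(S(x))$, and at most $2^d$ larger ones. Indeed, a cube $Q\in\D$ meets $\Omega_T$, with $\ell(T)\ge\ell(Q)$, only if $T$ is the smallest cube of $\T$ containing $Q$.

Order $\T$ by nonincreasing side, which is possible by \eqref{eq:pack}. Let $c_0:=0$, and let $c_1,c_2,\dots$ be the labels $a^1_T,a^2_T$, $T\in\T$, in this order. We call \emph{cells} the set $\Omega_0$ and the nonnegligible sets
\[
G=\Omega^l_T\cap\{x:S(x)=S\}\cap R,\qquad T\text{ attached to }R.
\]
The cells form a Caccioppoli partition, whose boundary lies in $\partial^*\Pa^0\cup\Sigma$ up to a null set.

A cell $G\ne\Omega_0$ is contained in a closed cube $Q_G$ of side $\ell_G:=\min\{\ell(T),\ell(S)\}$. Each $T$ occurs with at most $2^d$ sets $S$ such that $\ell(S)\ge\ell(T)$, and each $S$ occurs with at most $2^d$ larger cubes $T$. Therefore
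\begin{equation}\label{eq:cells}
\sum_{G\ne\Omega_0}\ell_G^{d-1}\le C\Lambda.
\end{equation}

Whether a cube $T'$ with $\ell(T')\ge\ell(T)$ is listed at $x\in G$ depends only on $S$ and $R$. Let $I_G$ consist of $0$ and of the indices of the labels of the cubes which are listed on $G$ and do not come after $T$. Let $I_{\Omega_0}:=\{0\}$. Then $\#I_G\le N:=C2^{qd}$, and $a^0=c_{i_G}$ on $G$ for some $i_G\in I_G$.

\emph{Step 2: rounding.} Set $f_{G,i}:=|c_i-c_{i_G}|$. Given $t\ge1$, for $x\in G$ define
\[
i(x):=\min\{i\in I_G:f_{G,i}(x)\le t\},\qquad a(x):=c_{i(x)}(x).
\]
Let $\Pa$ be the partition into the level sets of $i(\cdot)$. Then $|u-a|\le C_4+t$. We choose $t$ at random in $[1,e^L]$ with law $\frac{\mathrm dt}{Lt}$, where $L:=2^qN$.

The new cuts are contained in
\[
\Gamma_t:=\bigcup_{G\ne\Omega_0}\bigcup_{i\in I_G}\{f_{G,i}=t\}\cap Q_G.
\]
Let $f(x)=|Wx+p|$ with $W\ne0$ skew-symmetric. There is a two-dimensional invariant plane on which $W$ is a rotation multiplied by its operator norm $\|W\|$. If $x'$ is the projection of $x$ onto this plane, then $f(x)\ge\|W\||x'-p'|$ for some $p'$, while $|\nabla f|\le\|W\|$. Hence $\int_{Q_G}|\nabla f|/f\dd x\le C\ell_G^{d-1}$. Constant functions $f_{G,i}$ do not contribute for a.e.\ $t$. By the coarea formula and \eqref{eq:cells},
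\begin{equation}\label{eq:Gt}
\mathbb E\big[\hn(\Gamma_t)\big]\le CN\Lambda/L.
\end{equation}
So for a.e.\ $t$ the partition $\Pa$ is a Caccioppoli partition, and $\partial^*\Pa\subset\partial^*\Pa^0\cup\Sigma\cup\Gamma_t$ up to a null set.

We now consider the old interfaces. Almost every $x\in\Gamma^0\sm\Sigma$ lies in the reduced boundary of two cells $G$, $G'$. We name them so that $G=\Omega_0$, or so that the cube $T$ of $G$ does not come after that of $G'$. Then $I_G$ is an initial segment of $I_{G'}$. This is clear if $G=\Omega_0$. Otherwise, since $x\notin\Sigma$, the two cells have the same $S$, and both lie in the same cube $R$ of side $2^q\ell(T)$.

If moreover $x\notin\Gamma_t$, the function $i(\cdot)$ is constant near $x$ on each of $G$ and $G'$. The two constants coincide, unless $t$ lies between $f_{G,i}(x)$ and $f_{G',i}(x)$ for some $i\in I_G$. These two numbers differ by at most $|[a^0](x)|\le2C_4+1$. So this event has probability at most $CN/L$. By Fubini's theorem and \eqref{eq:first},
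\begin{equation}\label{eq:old}
\mathbb E\big[\hn\big((\partial^*\Pa\cap\Gamma^0)\sm(\Sigma\cup\Gamma_t)\big)\big]\le CN\Lambda/L.
\end{equation}

By \eqref{eq:Sigma}, \eqref{eq:Gt} and \eqref{eq:old}, there is $t\in[1,e^L]$ such that the part of $\partial^*\Pa$ outside $\partial^*\Pa^0\sm\Gamma^0$ has measure at most $C2^{-q}\Lambda$. We take the least $q$ such that $C2^{-q}\le\theta$. Then \eqref{eq:decb} follows from \eqref{eq:first} and \eqref{eq:Gamma}. Since $L\le C\theta^{-d-1}$, \eqref{eq:deca} follows from $|u-a|\le C_4+e^L$ and \eqref{eq:BD}. The proof of Theorem~\ref{thm:dec} is complete.\qed

\begin{remark}\label{rem:theta}
One cannot take $\theta=0$, and any admissible constant satisfies $C_\theta\ge c/\theta$. Let $u(x)=tx$ on the unit ball $\Omega$, so that $J_u=\emptyset$ and $\hmu_u(\Omega)=t|\Omega|$. By \eqref{eq:deca}, each $P_n$ has essential diameter at most $2C_\theta/t$. The isoperimetric inequality and \eqref{eq:decb} then give $|\Omega|\le C\,C_\theta t^{-1}(\theta\Lambda+\hn(\partial\Omega))$. Now let $t\to\infty$.
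\end{remark}

\section{Proof of the compactness theorem}\label{sec:comp}

\subsection{Compactness}
The second part of Theorem~\ref{thm:main} follows from Theorem~\ref{thm:dec}, applied to each $u_k$, and from the compactness of $BD$ in $L^1_{\rm loc}$.

For the first part, let $n(x)$ be the index such that $x\in P_{n(x)}$, and fix an integer $m\ge1$. Choose open sets $\Omega'\Subset\Omega''\Subset\Omega$, with $\Omega''$ smooth, such that $\hn((\Omega\sm\Omega')\cap\partial^*\Pa)\le1/m$. Since $\hmu_{u_k/m}\le\hmu_{u_k}$, we can apply Theorem~\ref{thm:dec} to $u_k/m$ in $\Omega''$, with a small $\theta$ independent of $k$. We obtain partitions $(R^i_k)_i$ of $\Omega''$ with bounded total perimeter, and $b^i_k\in\Rig$, such that
\[
|u_k-b^i_k|\le mC_\theta\ \text{ a.e.\ on }R^i_k,\qquad\hn\Big(\Big(\Omega''\cap\bigcup_i\partial^*R^i_k\Big)\sm J^m_{u_k}\Big)\le\frac1m.
\]
We order the sets by decreasing volume. Along a subsequence, $\sum_i|R^i_k\triangle R^i|\to0$ for some partition $(R^i)_i$ of $\Omega''$.

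Suppose that $|R^i\cap P_n|>0$. By \eqref{eq:CCb}, for large $k$ the rigid motions $b^i_k-a^n_k$ are uniformly bounded on sets whose measure stays away from $0$. So they form a bounded sequence in $\Rig$. By \eqref{eq:CCa} this can happen for only one $n$. Thus each $R^i$ is contained in one set $P_{\nu(i)}$, up to a null set. Define $n_k:=\nu(i)$ on $R^i_k$. Then $|\{n_k\ne n\}\cap\Omega''|\to0$.

By the coarea formula for $\dist(\cdot,\Omega')$, there are open sets $\Omega'\subset U_k\Subset\Omega''$ with $\hn(\partial U_k)<+\infty$ and the following two properties. First, $\hn$-a.e.\ point of $\partial U_k$ is a density point of the level sets of $n_k$ and of $n$ to which it belongs. Second, $\hn(\partial U_k\cap\{n_k\ne n\})\to0$. Set
\[
P^l_k:=(\{n_k=l\}\cap U_k)\cup(P_l\sm U_k).
\]
These sets form a Caccioppoli partition $\Pa_k$ of $\Omega$. For large $k$ in the subsequence,
\[
\hn\big((\Omega\cap\partial^*\Pa_k)\sm J^m_{u_k}\big)\le\frac3m,\qquad\sum_l|P^l_k\triangle P_l|\le2^{-m}.
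\]
For each $m$ we pick one such index $k=k_m>k_{m-1}$, and we set $\sigma_{k_m}:=m$. Then \eqref{eq:mainb} holds. By the Borel--Cantelli lemma, a.e.\ $x$ belongs to $P^{n(x)}_{k_m}$ for all large $m$, so \eqref{eq:maina} follows from \eqref{eq:CCb}. Finally, $J_{y_k}\subset J_{u_k}\cup\partial^*\Pa_k$ up to an $\hn$-null set, and $e(y_k)=e(u_k)$ a.e. This proves Theorem~\ref{thm:main}.\qed

\begin{remark}
The proof does not use \eqref{eq:CCc}. By lower semicontinuity of the perimeter, \eqref{eq:mainb} gives $\hn(\Omega\cap\partial^*\Pa)\le\liminf_k\hn(J^{\sigma_k}_{u_k})$, which implies \eqref{eq:CCc} along the subsequence. Note also that the Griffith energy of $y_k$ exceeds that of $u_k$ by at most $o(1)$, for any bulk density depending on $x$ and $e(u)$.
\end{remark}

\subsection{Further consequences}

\begin{proof}[Proof of Corollary~\ref{cor:KP}]
Let $\sigma:=\|e(u)\|_{L^1(\Omega)}/S$. By the slicing formulas for $e(u)$ and $J_u$ \cite[Theorems~8.1 and~9.1]{DM13},
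\[
\hmu_{u/\sigma}(\Omega)\le\sigma^{-1}\|e(u)\|_{L^1(\Omega)}+\hn(J_u).
\]
So Theorem~\ref{thm:dec} applies to $u/\sigma$ with $\Lambda\le2S$, and we multiply the result by $\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fine}]
The statement is local, so we may assume that $\Omega$ is a ball. By Theorem~\ref{thm:dec}, $u$ is the sum of a $BD$ function and of a piecewise rigid motion. Both are approximately differentiable a.e.

Applying the theorem to large multiples of $u$, we find piecewise rigid motions $a_m$, on Caccioppoli partitions $\Pa_m$, such that $\|u-a_m\|_{L^\infty}\le1/m$. For $\hn$-a.e.\ $x$ and every $m$, the point $x$ is a density point of one set of $\Pa_m$, or lies in the reduced boundary of two of them. The normals of two rectifiable sets agree, up to sign, a.e.\ on their intersection. So for $\hn$-a.e.\ $x$ there is a hyperplane through $x$, independent of $m$, on each side of which every $a_m$ has an approximate limit at $x$. By uniform convergence the same is true of $u$. Hence $u$ has an approximate limit at $x$, or $x\in J_u$.

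Now let $u\in BD(\Omega)$. For $\hn$-a.e.\ $x$ we also have $\limsup_{r\to0}r^{1-d}|\mathrm Eu|(B(x,r))<+\infty$, since $|\mathrm Eu|$ is a finite measure. At such a point, the functions $u_r(z):=u(x+rz)$ are bounded in $L^{d/(d-1)}(B(0,1))$ up to rigid motions. Since $u_r$ converges in measure as $r\to0$, these rigid motions are bounded, by \eqref{eq:remez}. So $u_r$ converges in $L^1(B(0,1))$. Thus $x$ is a Lebesgue point of $u$, or a jump point in the $L^1$ sense, and $\hn(S_u\sm J_u)=0$.
\end{proof}

\end{document}
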